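\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Warning}{Warning}[section]
\theoremstyle{remark}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\Y}{\mathsf Y}
\newcommand{\cc}{\mathsf c}
\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
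\newcommand{\Av}{\operatorname{Av}}

\title[Heat equation for the Gaspard--Gilbert process]{Hydrodynamic limit of the Gaspard--Gilbert model of heat conduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Markov process of energy exchanges which Gaspard and Gilbert associated to a lattice of confined, rarely colliding hard balls. The process is of non-gradient type, its rates are neither bounded nor bounded away from zero, and its energy current is not controlled by the entropy. We prove that in every dimension, starting from local equilibrium with a smooth positive profile, the temperature $\Theta$ evolves on the diffusive scale by the nonlinear heat equation with conductivity $\kappa\sqrt{\Theta}$, where $\kappa>0$ is given by a variational formula. This carries out the second step of the Gaspard--Gilbert program for Fourier's law. The result covers a class of exchange processes with rates homogeneous of any degree $m\in(0,1)$. The proof combines 2-scale convergence, as developed for degenerate resistor networks, with a relative entropy weighted by the temperature.
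\end{abstract}

\maketitle

\section{Introduction}

Deriving Fourier's law from a mechanical system is a basic problem of statistical physics \cite{BLR}. Gaspard and Gilbert \cite{GG1,GG2,GG3} proposed to do it in two steps, for a lattice of hard balls each trapped in its own chaotic billiard cell. If neighboring balls meet rarely, then each ball forgets its position and direction between two meetings, and the kinetic energies should become a Markov jump process. To prove this is the first step. In the resulting process two neighbors with total energy $s$ redistribute it at a rate of order $\sqrt s$. The second step is to prove that, on the diffusive scale, the temperature of this process solves
\begin{equation}\label{intro}
\frac n2\,\partial_t\Theta=\nabla\cdot\bigl(\kappa\sqrt{\Theta}\,\nabla\Theta\bigr)\,,
\end{equation}
$n$ being the dimension of the balls. The second step was put forward as a mathematical problem by Grigo, Khanin and Sz\'asz \cite{GKS} (see also \cite{BGST,S1}). To our knowledge it has remained open, even for a one-dimensional chain.

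In this work we solve this problem, for discs and for spheres and in every lattice dimension (cf.~Theorem \ref{teo1}, Corollary \ref{cor1} and Section \ref{sec_GG}). We assume that the initial law is a local equilibrium, in the sense of relative entropy, with a smooth positive profile. We impose no cut-off on the rates and assume no moment bound at positive times. We do not address the first step.

Three features place the process outside the existing theory. It is of non-gradient type, so that $\kappa$ is not a static average \cite{GG4,S2}. Its rates vanish at low energy and diverge at high energy. Finally, the energy current grows like the power $3/2$ of the energy, while the equilibrium measures have exponential tails. Hence the entropy inequality gives no bound on the current.

Concerning earlier results, the spectral gap was estimated in \cite{GKS} for rates bounded from below. Sasada \cite{S1} obtained a bound of the right order for the degenerate rates (see also \cite{CPT}). The variational formula for $\kappa$ is studied in \cite{GG4,S2}. Hydrodynamic limits are known for gradient models of energy exchange, such as the one of \cite{KMP} (see \cite{FGHS} for a recent treatment). The non-gradient method of Varadhan \cite{V} and Quastel \cite{Q} is well developed for lattice gases \cite{BS,FGW,FUY,KL}. For non-gradient models of energy transport it has given the equilibrium fluctuations of certain diffusions \cite{H,OS}. The preprint \cite{LOS} also concerns diffusions.

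Our proof starts from Faggionato's approach to the conductivity of random resistor networks \cite{F1}, which builds on \cite{A,F2,Nu,ZP}. There one takes a 2-scale limit of the gradient of the potential, in the $L^2$ space weighted by the conductances. Testing with solenoidal forms shows that the limit is a macroscopic gradient plus a potential form, and oscillating test functions show that it is itself solenoidal. No ellipticity is required, and the boundedness of the potential disposes of the cut-offs. We regard the configuration space as a network whose conductances are the equilibrium jump rates, and whose potential is the logarithm of the probability density. We then follow the same scheme (Section \ref{sec_2scale}). No two-block estimate is needed.

Two further ingredients are necessary. The first is a version of Varadhan's theorem on closed forms for degenerate unbounded weights (Theorem \ref{teo2}), which we prove by working with truncated potentials. The second deals with large energies. In Yau's method \cite{Yau} one differentiates the entropy relative to the local equilibrium, and the energy current appears. We differentiate instead
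\begin{equation}\label{idea}
\int_0^\infty\bigl(\text{relative entropy of the marginal on }\{\Theta>\theta\}\bigr)\,d\theta\,.
\end{equation}
Each site is now counted with weight $\Theta$, and the energy current cancels exactly. It is replaced by the flux of entropy through the level sets of $\Theta$, which grows only like the square root of the energy. The functional \eqref{idea} is a microscopic counterpart of the relative energy used by Feireisl and Novotn\'y for the Navier--Stokes--Fourier system \cite{FN} (see \cite{BFN} for measure-valued solutions). Bounds on the entropy flux between a region and its complement go back to Holley and Stroock \cite{HS} and Fritz \cite{Fr}. Here we need a bound with the exact constant.

\smallskip
\noindent{\bf Outline of the paper}. Section \ref{sec_MM} contains the model and the main results, and Section \ref{sec_ex} the examples. Section \ref{sec_pre} collects some variance estimates. Sections \ref{sec_forms} and \ref{sec_closed} concern forms in equilibrium. In Section \ref{sec_2scale} we identify the 2-scale limit points, and in Section \ref{sec_flux} we derive a local entropy inequality. The proof is completed in Section \ref{sec_proof}.

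\section{Models and main results}\label{sec_MM}

We fix $d\ge1$, $\gamma>0$ and $m\in(0,1)$. We set $\T=\R^d/\Z^d$, $\T_N=(\Z/N\Z)^d$ and $\Lambda_\ell=\{-\ell,\dots,\ell\}^d$. A \emph{box} is a product of finite integer intervals. A \emph{bond} is a pair $(x,x+e_i)$, where $e_1,\dots,e_d$ is the canonical basis, and $b_i:=(0,e_i)$.

A configuration $\eta$ assigns an energy $\eta_x\ge0$ to each site. We set $\cX=[0,\infty)^{\Z^d}$ and view configurations on $\T_N$ as periodic elements of $\cX$. Translations act by $(\tau_x\eta)_y=\eta_{x+y}$ and $\tau_xg=g\circ\tau_x$. A function is \emph{local} if it depends on finitely many energies. We write $\mu[f]$ for $\int f\,d\mu$, and $s_W:=\sum_{x\in W}\eta_x$.

Given a pair $b=(x,y)$ of distinct sites and $\alpha\in[0,1]$, let $\eta^{b,\alpha}$ be obtained by replacing $(\eta_x,\eta_y)$ with $(\alpha s_b,(1-\alpha)s_b)$. We set
\[
\beta_b:=\eta_x/s_b\,,\qquad j_b:=\eta_x-\alpha s_b\,,\qquad \nabla_bF(\eta,\alpha):=F(\eta^{b,\alpha})-F(\eta)\,,
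\]
with $\beta_b:=1/2$ if $s_b=0$. Thus $j_b$ is the energy passed from $x$ to $y$.

Let $\pi$ be the Beta$(\gamma,\gamma)$ distribution. The exchanges are described by a nonnegative kernel $K(\beta,d\alpha)=k(\beta,\alpha)\,d\alpha$ on $[0,1]$.

\smallskip
{\bf Assumptions.} We require that:
\begin{itemize}
\item[(A1)] the measure $\pi(d\beta)K(\beta,d\alpha)$ is symmetric, and $k(1-\beta,1-\alpha)=k(\beta,\alpha)$;
\item[(A2)] $K(\beta,\cdot)\ge c\,\pi$ for some $c>0$ and all $\beta$;
\item[(A3)] $\sup_\beta\int_0^1k(\beta,\alpha)^{1+\e_0}d\alpha<\infty$ for some $\e_0>0$;
\item[(A4)] $\beta\mapsto K(\beta,\cdot)$ is weakly continuous on $[0,1]$.
\end{itemize}
(A1) expresses reversibility and reflection symmetry. (A2) and (A3) concern only the way the energy of a pair is shared. They do not bound the jump rates, which carry the factor $s_b^m$ below.

\begin{Definition}[Energy exchange process]
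The process on $\T_N$, in diffusive time, has generator
\[
L_N=N^2\sum_{b\text{ bond}}L_b\,,\qquad L_bF(\eta)=s_b^m\int K(\beta_b,d\alpha)\,\nabla_bF(\eta,\alpha)\,.
\]
We write $\mu^N_t$ for its law at time $t$.
\end{Definition}

The total energy is conserved and the rates are bounded on each of its level sets, so the process is well defined.

For $T>0$ let $\nu_T$ be the product measure whose marginals are Gamma distributions of shape $\gamma$ and scale $T$, and let $\nu_0$ be the Dirac mass at $\eta\equiv0$. These measures are reversible and $\nu_T[\eta_0]=\gamma T$. For a positive function $\Theta$ on $\T$, the local equilibrium $\nu^N_\Theta$ is the analogous product measure on $\T_N$ with scale $\Theta(x/N)$ at $x$.

\begin{Definition}[Effective conductivity]\label{def_kappa}
We set
\[
\kappa:=\inf_g\ \frac12\sum_{i=1}^d\nu_1\Bigl[s_{b_i}^m\int K(\beta_{b_i},d\alpha)\Bigl(\delta_{i,1}\,j_{b_i}+\sum_{x\in\Z^d}\nabla_{b_i}\tau_xg\Bigr)^2\Bigr]\,,
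\]
where $g$ varies among the bounded continuous local functions.
\end{Definition}

Clearly $\kappa<\infty$, and Lemma \ref{lem_B} below gives $\kappa>0$. Given a positive $\Theta_0\in C^\infty(\T)$, let $\Theta(t,u)$ solve
\begin{equation}\label{heat}
\gamma\,\partial_t\Theta=\nabla\cdot\bigl(\kappa\,\Theta^m\nabla\Theta\bigr)\,,\qquad\Theta(0,\cdot)=\Theta_0\,.
\end{equation}
By classical parabolic theory \cite{LSU} there is a unique positive smooth solution on $[0,\infty)\times\T$. Its values lie between $\Theta_-:=\min\Theta_0$ and $\Theta_+:=\max\Theta_0$. Below $H(\cdot|\cdot)$ denotes relative entropy.

\begin{Theorem}\label{teo1}
Assume {\rm(A1)--(A4)} and $H(\mu^N_0|\nu^N_{\Theta_0})=o(N^d)$. Then, for every $t\ge0$,
\[
\lim_{N\to\infty}N^{-d}H\bigl(\mu^N_t\,|\,\nu^N_{\Theta(t,\cdot)}\bigr)=0\,.
\]
\end{Theorem}

\begin{Corollary}\label{cor1}
Under the same assumptions, for all $t\ge0$, $\varphi\in C(\T)$ and $\delta>0$,
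\[
\lim_{N\to\infty}\mu^N_t\Bigl(\Bigl|N^{-d}\sum_x\varphi(x/N)\eta_x-\gamma\int_\T\varphi(u)\Theta(t,u)\,du\Bigr|>\delta\Bigr)=0\,.
\]
\end{Corollary}
\begin{proof}
By Chernoff's bound the event has $\nu^N_{\Theta(t,\cdot)}$-probability at most $e^{-cN^d}$ for large $N$. We conclude by the inequality $\mu(E)\le(\log2+H(\mu|\nu))/\log(1/\nu(E))$.
\end{proof}

\subsection{Reduction to bounded initial densities}\label{sec_red}
Let $f=d\mu^N_0/d\nu^N_{\Theta_0}$ and replace $f$ by $(f\wedge n)\vee n^{-1}$, normalized. As $n\to\infty$ at fixed $N$, the initial relative entropies converge, and the laws at time $t$ converge in total variation. Relative entropy is lower semicontinuous. Hence, taking $n=n(N)$ large, we see that it suffices to prove Theorem \ref{teo1} when $f$ and $1/f$ are bounded for each $N$. We assume this from now on.

Let $\lambda(d\eta)=\prod_x\eta_x^{\gamma-1}d\eta_x/\Gamma(\gamma)$, the set of sites being clear from the context. Let $p_t=d\mu^N_t/d\lambda$. By (A1), $p_t=e^{tL_N}p_0$. Writing $s$ for the total energy, we get
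\begin{equation}\label{regular}
C_N^{-1}e^{-s/\Theta_-}\le p_t\le C_Ne^{-s/\Theta_+}\,,\qquad|\partial_tp_t|\le C_Ns^me^{-s/\Theta_+}\,.
\end{equation}
We often drop $t$ and $N$, and write $p_A$ for the density of the marginal on $A\subset\T_N$. By \eqref{regular}, $|\log p_A|\le C_N(1+s)$. This justifies the differentiations and the integrations by parts below.

\begin{Warning}
Except in this subsection, the constants $c,C>0$ do not depend on $N$. They may change from line to line. A dependence on an auxiliary set or scale is shown by a subscript.
\end{Warning}

\section{Examples}\label{sec_ex}

\subsection{The Gaspard--Gilbert processes}\label{sec_GG}
Let $n\in\{2,3\}$, $\gamma=n/2$ and $m=1/2$. Two balls in $\R^n$ have given energies and independent uniform directions. They collide along a fixed axis, at a rate proportional to their relative speed along it, and swap their velocity components along it. Hence, up to the choice of the time unit,
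\begin{equation}\label{GG}
\int K(\beta,d\alpha)\phi(\alpha)=E\bigl[\,|v-v_*|\,\phi(\beta-v^2+v_*^2)\bigr]\,,
\end{equation}
where $v=\sqrt\beta\,\omega$, $v_*=\sqrt{1-\beta}\,\omega_*$, and $\omega,\omega_*$ are the first coordinates of two independent uniform unit vectors of $\R^n$. Formula \eqref{GG} gives (A4), so it is enough to check (A1)--(A3) for $0<\beta<1$.

Averaging over signs turns $|v-v_*|$ into $|v|\vee|v_*|$. The variable $v^2$ has density $c\,\beta^{1-\gamma}z^{-1/2}(\beta-z)^{\gamma-3/2}$ on $(0,\beta)$, and similarly for $v_*^2$. Setting $A=\alpha\wedge\beta$ and $B=1-\alpha\vee\beta$, we find
\[
k(\beta,\alpha)=c\,[\beta(1-\beta)]^{1-\gamma}\int_0^{A\wedge B}z^{-1/2}\bigl[(A-z)(B-z)\bigr]^{\gamma-3/2}dz\,.
\]
This implies (A1). For $n=3$ we get the kernel of \cite{GG3,GKS},
\[
k(\beta,\alpha)=c\,\sqrt{\frac{\min\{\alpha,1-\alpha,\beta,1-\beta\}}{\beta(1-\beta)}}\,,
\]
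which lies between $c\sqrt{\alpha(1-\alpha)}$ and $c\sqrt2$. For $n=2$ we get the kernel of \cite{GG1,GG2},
\[
k(\beta,\alpha)=c\int_0^{\pi/2}\bigl(A\vee B-(A\wedge B)\sin^2\phi\bigr)^{-1/2}d\phi\,,
\]
which lies between $c'$ and $c'|\alpha+\beta-1|^{-1/2}$. In both cases (A2) and (A3) hold, and \eqref{heat} becomes \eqref{intro}.

\subsection{Complete redistribution}
The choice $K(\beta,\cdot)=\pi$ satisfies (A1)--(A4) for every $\gamma>0$. These are the reference processes of \cite{S1}. For $\gamma=1$ one obtains the model of \cite{KMP} with the energy-dependent rate $(\eta_x+\eta_y)^m$.

\section{Preliminary facts on the microcanonical measures}\label{sec_pre}

For a finite set $W$, let $\Pi_W$ be the operator which averages $(\eta_x/s_W)_{x\in W}$ according to the Dirichlet$(\gamma,\dots,\gamma)$ law, keeping $s_W$ and the other energies fixed. Under $\lambda$ and under each $\nu_T$ it is the conditional expectation given $s_W$ and $\eta_{W^c}$. We write $\Var_WF\in[0,\infty]$ for the corresponding variance, and
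\[
\cV_W(F):=s_W^m\Var_WF\,.
\]
By (A1), (A2) and the bound $\sup_\beta K(\beta,[0,1])<\infty$, for every pair $b$ we have
\begin{equation}\label{compare}
c\,\cV_b(F)\le\Pi_b\Bigl[s_b^m\int K(\beta_b,d\alpha)|\nabla_bF|^2\Bigr]\le C\,\cV_b(F)\,.
\end{equation}
We also note that $\Pi_W|F\circ\rho-F|^2\le4\Var_WF$ if $\rho$ permutes the energies in $W$.

\begin{Lemma}\label{lem_gap}
If $W=\{x_1,\dots,x_n\}$ with $n\ge2$, then
\[
\cV_W(F)\le C_n\sum_{l=1}^{n-1}\Pi_W\cV_{\{x_l,x_{l+1}\}}(F)\,.
\]
In particular, for a box $W$ we have $\cV_W(F)\le C_W\sum_b\Pi_W\cV_b(F)$, the sum being over the bonds of $W$.
\end{Lemma}
\begin{proof}
By scaling we take $s_W=1$. Call $\Sigma$ the sum on the right and let $O=\{\eta_{x_l}\le1/(2n^2)\ \forall l<n\}$. Fix $z\in\{1,\dots,n\}$ and sample $\eta$ from the Dirichlet law. Bring the energy $\eta_{x_z}$ to $x_1$ by transpositions of consecutive sites. Then resample the pairs $(x_1,x_2),\dots,(x_{n-1},x_n)$ in this order, with independent fractions of law $\pi$. Call $\eta^*$ the outcome. All intermediate configurations have the Dirichlet law.

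On the event $E_z=\{\eta_{x_z}\ge1/n,\ \eta^*\in O\}$ each pair has energy at least $1/(2n)$ when it is used. Hence $E[\1_{E_z}|F(\eta^*)-F(\eta)|^2]\le C_n\Sigma$. On $E_z$ all the resampled fractions are at most $1/2$. Therefore, given $\eta$ with $\eta_{x_z}\ge1/n$, the density of $(\eta^*_{x_l})_{l<n}$ on $O$ is at least $c_n\prod_{l<n}(\eta^*_{x_l})^{\gamma-1}$. This dominates a multiple of the Dirichlet density on $O$.

Some $z$ always satisfies $\eta_{x_z}\ge1/n$. Summing over $z$ we get $E[\1_O(\eta')|F(\eta')-F(\eta)|^2]\le C_n\Sigma$ for independent Dirichlet samples $\eta,\eta'$, which bounds the variance. For the last claim, enumerate the box along a nearest-neighbor path.
\end{proof}

The next bound is due to Caputo \cite{C}. We recall its proof in Appendix \ref{app}.

\begin{Lemma}\label{lem_caputo}
For bounded $F$, $\ \Var_WF\le\frac{2\gamma+1}{\gamma|W|}\sum_{\{x,y\}\subset W}\Pi_W\Var_{\{x,y\}}F$.
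\end{Lemma}

For a function of $\eta_x$ alone, the configurations in which $\eta_y$ holds most of a large total energy can be discarded:

\begin{Lemma}\label{lem_hardy}
There are $C,s_0$ such that, for $b=(x,y)$, all bounded measurable $g$ and all measurable $\phi$,
\[
\nu_1\bigl[\cV_b(g(\eta_x))\bigr]\le C\,\nu_1\Bigl[s_b^m\bigl(g(\eta_x)-\phi(s_b)\bigr)^2\1\bigl(\eta_x\ge s_b/4\text{ or }s_b\le s_0\bigr)\Bigr]\,.
\]
\end{Lemma}
\begin{proof}
Let $v(s)$ be the variance of $g(\alpha s)$ under $\pi$, and let $V(s)$ be the $\pi$-mean of $(g(\alpha s)-\phi(s))^2\1(\alpha\ge1/4\text{ or }s\le s_0)$. With $\varrho(s)=s^{m+2\gamma-1}e^{-s}$ we must show that $\int v\varrho\le C\int V\varrho$.

For $s\le s_0$ we have $v(s)\le V(s)$. For any $s$, the law of $\alpha s$ restricted to $[0,s/3]$ is at most $C$ times the law of $\alpha s/2$. So $\pi[\1(\alpha\le1/3)(g(\alpha s)-\bar g)^2]\le Cv(s/2)$, where $\bar g$ is the mean of $g(\alpha s/2)$. Comparing $\bar g$ and $\phi(s)$ on $\{1/4\le\alpha\le1/3\}$ gives $v(s)\le CV(s)+Cv(s/2)$, with $C$ independent of $s_0$. Finally
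\[
\int_{s_0}^\infty v(s/2)\varrho(s)\,ds\le2^{m+2\gamma}e^{-s_0/2}\int v\varrho<\infty\,.
\]
For large $s_0$ this term can be absorbed in the left-hand side.
\end{proof}

\section{Square integrable forms and effective conductivity}\label{sec_forms}

Fix $T>0$. For a bond $b$ let $\nu_T^b(d\eta,d\alpha)=\nu_T(d\eta)\,s_b^mK(\beta_b,d\alpha)$. By (A1) this finite measure is invariant under the \emph{reversal} $(\eta,\alpha)\mapsto(\eta^{b,\alpha},\beta_b)$. By (A2) it has the same null sets as $\nu_T\otimes\pi$.

A \emph{square integrable form} is a vector $w=(w_1,\dots,w_d)$ with $w_i\in L^2(\nu_T^{b_i})$. We use the scalar product
\[
\langle w,w'\rangle_T=\frac12\sum_i\nu_T^{b_i}[w_iw_i']\,.
\]
For $b=(x,x+e_i)$ we set $w_b(\eta,\alpha)=w_i(\tau_x\eta,\alpha)$. Given $a\in\R^d$ and a bounded local $g$, we define the forms $v^a$ and $\mathrm dg$ by
\[
v^a_i:=a_i\,j_{b_i}\,,\qquad(\mathrm dg)_i:=\sum_x\nabla_{b_i}\tau_xg\,.
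\]
The space $L^2_{\rm pot}$ of \emph{potential forms} is the closure of the forms $\mathrm dg$ with $g$ bounded, continuous and local. By dominated convergence it contains $\mathrm dg$ also when $g$ is only bounded, measurable and local. Its orthogonal complement is the space $L^2_{\rm sol}$ of \emph{solenoidal forms}.

Let $\bar v^a$ be the orthogonal projection of $v^a$ on $L^2_{\rm sol}$. By (A1) the quadratic form $a\mapsto\|\bar v^a\|_T^2$ is invariant under the symmetries of $\Z^d$, hence it is a multiple of $|a|^2$. By scaling and Definition \ref{def_kappa},
\begin{equation}\label{kappa}
\langle\bar v^a,v^{a'}\rangle_T=\langle\bar v^a,\bar v^{a'}\rangle_T=\kappa\,T^{m+2}\,a\cdot a'\,.
\end{equation}

As in \cite{F1,ZP}, the slope $a$ can be read off by testing against a solenoidal form. Here an explicit one is available. Let $\chi_i=\eta_{e_i}^m-\eta_0^m$, $c_m=\nu_1[\eta_0^m]$ and
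\[
\cB_i(w):=\frac12\,(\nu_T\otimes\pi)\bigl[w_i\,\nabla_{b_i}\chi_i\bigr]\,.
\]
Since $\Pi_{b_i}\chi_i=0$, we have $\cB_i(w)=\nu_T[F\chi_i]$ whenever $w_i=\nabla_{b_i}F$ and $s_{b_i}^mF$ is integrable.

\begin{Lemma}\label{lem_B}
It holds $\cB_i(\bar v^a)=m\,c_mT^{m+1}a_i$. In particular $\kappa>0$.
\end{Lemma}
\begin{proof}
As $|\chi_i|\le s_{b_i}^m$, (A2) shows that $\cB_i$ is a continuous functional. By translation invariance,
\[
\cB_i(\mathrm dg)=\sum_x\Cov(\tau_xg,\eta_{e_i}^m)-\sum_x\Cov(\tau_xg,\eta_0^m)=0\,.
\]
Thus $\cB_i(\bar v^a)=\cB_i(v^a)$. Since $j_{b_i}=\nabla_{b_i}\eta_{e_i}$, this equals $a_i\Cov(\eta_0,\eta_0^m)=a_i\,m\,c_mT^{m+1}$.
\end{proof}

\begin{Definition}
A square integrable form $w$ is \emph{closed} if for every box $W$ there is a measurable $F_W:\cX\to\R$ such that $w_b=\nabla_bF_W$ a.e., for all bonds $b\subset W$. We call $F_W$ a \emph{potential} of $w$ on $W$.
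\end{Definition}

For example, $v^a$ is closed, with potential $\sum_{x\in W}(a\cdot x)\eta_x$.

\begin{Theorem}\label{teo2}
If $w$ is closed, then $w-v^a\in L^2_{\rm pot}$ for some $a\in\R^d$. In particular, a closed solenoidal form equals $\bar v^a$ for some $a\in\R^d$.
\end{Theorem}

\section{Proof of Theorem \ref{teo2}}\label{sec_closed}

By scaling we take $T=1$, and we write $\nu=\nu_1$. By Lemma \ref{lem_gap}, two potentials on $W$ differ by a function of $(s_W,\eta_{W^c})$. Hence the increment of $F_W$ under a permutation of finitely many energies, or under the resampling of any pair, is the same for all large $W$. These increments are translation covariant. When only increments matter we write $F$ for $F_W$.

\begin{Lemma}\label{lem_sub}
There is $a\in\R^d$ such that the potentials $F$ of $w-v^a$ satisfy $\nu[\cV_{\{0,z\}}(F)]=o(|z|^2)$ as $|z|\to\infty$.
\end{Lemma}
\begin{proof}
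Let first $F$ be the potential of any closed form. Take a shortest lattice path $0=x_0,\dots,x_n=z$ made of at most $d$ straight pieces, with $n\ge2$. Let $\sigma\eta$ be the configuration which along the path reads $(\eta_{x_1},\dots,\eta_{x_{n-1}},\eta_0,\eta_z)$, and let $D=F\circ\sigma-F$. With $\eta'=\eta^{(0,z),\alpha}$ we have
\begin{equation}\label{three}
\nabla_{(0,z)}F(\eta,\alpha)=D(\eta)+\nabla_{(x_{n-1},x_n)}F(\sigma\eta,\alpha)-D(\eta')\,.
\end{equation}
We work under $\nu\otimes\pi$, so that $\eta'$ has law $\nu$.

\emph{Uniform integrability.} Following an idea of \cite{S1}, we let the larger energy take part in every move. If $\eta_0\ge\eta_z$, we obtain $\sigma\eta$ by carrying $\eta_0$ to $x_{n-1}$ with transpositions. Otherwise we carry $\eta_z$ to $x_1$, and then move the two adjacent energies $\eta_0,\eta_z$ together to the end of the path by cyclic permutations of three sites. In both cases each move is a permutation $\rho$ of a set $V$ of three consecutive sites of the path, and at that moment $s_V\ge(\eta_0+\eta_z)/2$. Hence
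\[
(\eta_0+\eta_z)^{m/2}|D|\le C\sum_{l\le3n}Z_l\,,
\]
where each $Z_l$ is distributed as $s_V^{m/2}|F\circ\rho-F|$ for some such $V$ and $\rho$. Only finitely many laws occur, and by Lemma \ref{lem_gap} and \eqref{compare} they have finite second moments. By \eqref{three} and convexity, the variables $|z|^{-2}(\eta_0+\eta_z)^m|\nabla_{(0,z)}F|^2$ are uniformly integrable.

\emph{Law of large numbers.} For $e=\pm e_i$ let $\rho_e$ be the transposition of $\eta_0$ and $\eta_e$. Set $Y_e=F\circ\rho_e-F$ and $\vartheta_e=\tau_e\circ\rho_e$. Then $Y_e\in L^2(\eta_0^m\nu)$. The map $\vartheta_e$ fixes $\eta_0$ and permutes the other coordinates with infinite orbits, so it is ergodic given $\eta_0$. By the mean ergodic theorem, the averages of $Y_e$ along $\vartheta_e$ converge in $L^2(\eta_0^m\nu)$ to $h_e(\eta_0):=\nu[Y_e|\eta_0]$. Since $Y_{-e}\circ\vartheta_e=-Y_e$, we have $h_{-e}=-h_e$.

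Let $h=(h_{e_1},\dots,h_{e_d})$. Carrying $\eta_0$ along the path writes $D$ as a sum of at most $d$ ergodic sums. So \eqref{three} gives
\begin{equation}\label{lln}
\nabla_{(0,z)}F=z\cdot\bigl(h(\eta_0)-h(\eta_0')\bigr)+o(|z|)\quad\text{in probability}.
\end{equation}
Exchanging the roles of $0$ and $z$, the same quantity equals $-z\cdot(h(\eta_z)-h(\eta_z'))+o(|z|)$. The law of $(\eta_0,\eta_z,\eta_0',\eta_z')$ does not depend on $z$. Taking $z=ne_i$ we conclude that $h(r)+h(r')$ is a.e.\ a function of $r+r'$. As $h$ is locally integrable on $(0,\infty)$, we may apply $\partial_r-\partial_{r'}$ in the sense of distributions. We get $h(r)=ra+{\rm const}$ for some $a\in\R^d$.

The main term in \eqref{lln} is then the increment of the potential of $v^a$. For the potential of $w-v^a$ we thus have $\nabla_{(0,z)}F/|z|\to0$ in probability. The uniform integrability, applied to this form, ends the proof.
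\end{proof}

We replace $w$ by $w-v^a$ and prove that $w\in L^2_{\rm pot}$. Let $\Lambda=\Lambda_\ell$, $W=\Lambda_{2\ell}$, $F=F_W$ and $M=\ell^{1+d/2}$. By Lemma \ref{lem_sub},
\[
\e_\ell:=\ell^{-2}\max_{x,y\in W}\nu[\cV_{\{x,y\}}(F)]\to0\quad\text{as }\ell\to\infty\,.
\]

\emph{Step 1: one can choose $F$ so that $F/M\to0$ in probability.} Fix $q\in\R$ and let $U=\exp(\mathrm iqF/M)$. For $x\ne y$ in $W$, the average of $\eta_z^m$ over $z\in W\setminus\{x,y\}$ exceeds $c_m/2$ outside an event of probability $e^{-c\ell^d}$. Using $|U|=1$, and then Lemma \ref{lem_gap} for three sites, we get
\begin{align*}
\nu[\Var_{\{x,y\}}U]&\le e^{-c\ell^d}+C\max_z\nu[\eta_z^m\Var_{\{x,y\}}U]\\
&\le e^{-c\ell^d}+C\max_z\nu[\cV_{\{x,y,z\}}(U)]\le e^{-c\ell^d}+Cq^2\ell^{-d}\e_\ell\,.
\end{align*}
By Lemma \ref{lem_caputo}, $\nu[\Var_WU]\to0$. Let $\eta,\eta'$ have law $\nu$, share $(s_W,\eta_{W^c})$ and be conditionally independent. We have shown that the characteristic function of $(F(\eta)-F(\eta'))/M$ tends to $1$, so this variable tends to zero in probability. Now subtract from $F$ a conditional median. Then $\nu(|F|>\delta M)\le2P(|F(\eta)-F(\eta')|>\delta M)\to0$ for all $\delta>0$.

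\emph{Step 2: inner bonds.} Choose $\delta_\ell\to0$ with $\nu(|F|>\delta_\ell M)\to0$. Let $\bar F$ be $F$ truncated at $\pm\delta_\ell M$, and let $g=\nu[\bar F|\eta_\Lambda]$. For a bond $b\subset W$, the difference $\nabla_b\bar F-w_b$ is bounded by $|w_b|$. It vanishes unless $|F|>\delta_\ell M$ at $\eta$ or at $\eta^{b,\alpha}$. By reversal and translation invariance, its norm in $L^2(\nu^b)$ tends to zero uniformly in $b$.

For $b\subset\Lambda$, integration over $\eta_{\Lambda^c}$ is an orthogonal projection in $L^2(\nu^b)$ and maps $\nabla_b\bar F$ to $\nabla_bg$. By martingale convergence it changes $w_b$ little if $b$ is far from $\Lambda^c$. Therefore
\begin{equation}\label{inner}
\sum_{b\subset\Lambda}\|\nabla_bg-w_b\|_{L^2(\nu^b)}=o(\ell^d)\,.
\end{equation}

\emph{Step 3: boundary bonds.} Fix $x\in\Lambda$. The quantity $\nu[\cV_{\{x,y\}}(g)]$ is the same for all $y\notin\Lambda$. As in \cite{KL,V}, we estimate it by averaging over $y\in W\setminus\Lambda$. Let $g_y=\nu[\bar F|\eta_\Lambda,\eta_y]$. We apply Lemma \ref{lem_hardy} at fixed $\eta_{\Lambda\setminus\{x\}}$, with $\phi=\Pi_{\{x,y\}}g_y$. On the event appearing there, $\eta_x+\eta_y\le C(1+\eta_x)$. Hence
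\[
\nu[\cV_{\{x,y\}}(g)]\le C\nu[\cV_{\{x,y\}}(g_y)]+C\nu\bigl[(1+\eta_x)^m(g_y-g)^2\bigr]\,.
\]
Neither truncation nor conditioning increases the first term, so it is at most $C\ell^2\e_\ell$. Given $\eta_\Lambda$, the functions $g_y-g$ are the projections of $\bar F$ on mutually orthogonal subspaces. Thus $\sum_y\nu[(g_y-g)^2|\eta_\Lambda]\le\delta_\ell^2M^2$. Averaging over $y$,
\[
\nu[\cV_{\{x,y\}}(g)]\le C\ell^2(\e_\ell+\delta_\ell^2)\,.
\]
There are $O(\ell^{d-1})$ bonds with exactly one endpoint in $\Lambda$. By \eqref{compare}, the sum of $\|\nabla_bg\|_{L^2(\nu^b)}$ over them is $o(\ell^d)$.

Finally, $(\mathrm dg)_i$ is the sum of the functions $\nabla_bg$ over the bonds $b$ parallel to $e_i$, each translated to $b_i$. By \eqref{inner} and Step 3, $|\Lambda|^{-1}\mathrm dg\to w$. \qed

\section{2-scale limit points}\label{sec_2scale}

We fix $t_0>0$ and abbreviate $\Av:=\int_0^{t_0}dt\,N^{-d}\sum_{x\in\T_N}$. For a bond $b$ we introduce the reversal invariant measure $\cc_b$ and the Dirichlet form $\cD_b$:
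\[
\cc_b(d\eta,d\alpha)=\lambda(d\eta)\,s_b^mK(\beta_b,d\alpha)\,,\qquad\cD_b(p)=\int(\nabla_b\sqrt p)^2d\cc_b\,.
\]
We will often use that
\begin{gather}
\int p\,L_bF\,d\lambda=-\frac12\int\nabla_bp\,\nabla_bF\,d\cc_b\,,\qquad\int p\,L_b\log p\,d\lambda\le-2\cD_b(p)\,,\label{parts}\\
\nabla_bp=2\sqrt p\,\nabla_b\sqrt p+(\nabla_b\sqrt p)^2\,.\label{root}
\end{gather}

By the entropy inequality the mean total energy is at most $CN^d$ at time $0$, hence at all times. Therefore $H(\mu_t|\nu_1)$ and $H(\mu_t|\nu^N_{\Theta(t,\cdot)})$ differ by at most $CN^d$. By \eqref{parts}, the former decreases at rate at least $2N^2\sum_b\cD_b(p_t)$. We obtain
\begin{equation}\label{apriori}
\sum_x\mu_t[\eta_x]+H(\mu_t|\nu^N_{\Theta(t,\cdot)})\le CN^d\,,\qquad\Av\cD_{x+b_i}(p_t)\le CN^{-2}\,.
\end{equation}

For a function $\Phi(t,u,\eta)$ on $[0,t_0]\times\T\times\cX$ we set $\Phi_x=\Phi(t,x/N,\tau_x\eta)$, and similarly if $\Phi$ depends also on $\alpha$. For $1\le i\le d$ and a box $W$ we define the measures
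\begin{align*}
P^N[\Phi]&=\Av\int p\,\Phi_x\,d\lambda\,,&S_W^N[\Phi]&=\Av\int N(p-\Pi_{x+W}p)\,s_{x+W}^m\Phi_x\,d\lambda\,,\\
Q_i^N[\Phi]&=\Av\int p\,\Phi_x\,d\cc_{x+b_i}\,,&M_i^N[\Phi]&=\Av\int N\,\nabla_{x+b_i}p\ \Phi_x\,d\cc_{x+b_i}\,.
\end{align*}
The ratio $N\nabla_bp/p$ plays here the role of the amorphous gradient in \cite{F1}.

By \eqref{root}, \eqref{apriori} and the Schwarz inequality, for bounded $\Phi\ge0$ we have
\begin{equation}\label{domM}
|M_i^N|[\Phi]\le C\bigl(Q_i^N[\Phi^2]^{1/2}+\|\Phi\|_\infty/N\bigr)\,.
\end{equation}
Moreover $\Pi_W(\sqrt p-\sqrt{\Pi_Wp})^2\le2\Var_W\sqrt p$. So Lemma \ref{lem_gap}, \eqref{compare} and \eqref{apriori} give in the same way
\begin{gather}
|S_W^N|[\Phi]\le C_W\bigl(P^N[s_W^m\Phi^2]^{1/2}+\|\Phi\|_\infty/N\bigr)\,,\label{domS}\\
\Av\int s_{x+W}^m\,|p-\Pi_{x+W}p|\,d\lambda\le C_W/N\,.\label{TV}
\end{gather}

\begin{Lemma}\label{lem_comp}
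Every subsequence has a further subsequence along which the following holds.
\begin{itemize}
\item[(i)] $P^N$ converges weakly to a measure $P$, and $P^N[\Phi]\to P[\Phi]$ if $\Phi$ is continuous and $|\Phi|\le C(1+s_W^m)$ for some box $W$. Moreover $Q_i^N$ converges weakly to $Q_i:=P\,s_{b_i}^mK(\beta_{b_i},d\alpha)$.
\item[(ii)] There is $w_i\in L^2(Q_i)$ such that $M_i^N[\Phi]\to Q_i[w_i\Phi]$ for all bounded measurable $\Phi$ which are continuous on $\{s_{b_i}>0\}$.
\item[(iii)] For each box $W$ there is $F_W\in L^2(s_W^mP)$ such that $S_W^N[\Phi]\to P[s_W^mF_W\Phi]$ for all bounded measurable $\Phi$ which are continuous on $\{s_W>0\}$.
\end{itemize}
\end{Lemma}
\begin{proof}
The bound $P^N[\eta_y]\le C$ gives tightness and, since $m<1$, the uniform integrability of $s_W^m$. By (A4), the function $s_{b_i}^m\int K(\beta_{b_i},d\alpha)\Phi$ is continuous if $\Phi$ is bounded and continuous. This proves (i).

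By \eqref{domM} the measures $|M_i^N|$ are bounded and tight. A weak limit $M_i$ of $M^N_i$ satisfies $|M_i[\Phi]|\le CQ_i[\Phi^2]^{1/2}$ for bounded continuous $\Phi$, so $M_i=w_iQ_i$ with $w_i\in L^2(Q_i)$. If $\Phi$ is continuous only on $\{s_{b_i}>0\}$, we multiply it by $1\wedge(s_{b_i}/\delta)$. By \eqref{domM} the error is $O(\delta^{m/2}+1/N)$. This proves (ii), and (iii) follows likewise from \eqref{domS}.
\end{proof}

We call $w=(w_1,\dots,w_d)$ a \emph{weak 2-scale limit} of $N\nabla p/p$.

\begin{Warning}
In the rest of this section and in the next one, $N\to\infty$ along a subsequence as in Lemma \ref{lem_comp}.
\end{Warning}

We set $T_W:=s_W/(\gamma|W|)$.

\begin{Lemma}\label{lem_loc}
The limit $T=\lim_\ell T_{\Lambda_\ell}$ exists $P$-a.e. Given $(t,u,T)$, the law of $\eta$ under $P$ is $\nu_T$. The law $\Y$ of $(t,u,T)$ has marginal $dt\,du$ and satisfies $\Y[T]<\infty$.
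\end{Lemma}
\begin{proof}
The operator $\Pi_W$ preserves bounded continuous functions. By \eqref{TV}, the measure $s_W^mP$ is $\Pi_W$-invariant. So is $P$, because $\Pi_W$ preserves $s_W$ and acts trivially on $\{s_W=0\}$. In particular, given $(t,u)$, the energies are exchangeable. As $P[\eta_0]<\infty$, the limit $T$ exists and is integrable. A Dirichlet vector is a vector of independent Gamma variables divided by their sum. Hence $\Pi_{\Lambda_\ell}g\to\nu_T[g]$ a.e.\ for bounded continuous local $g$, which identifies the conditional law.
\end{proof}

Note that $Q_i$ does not charge $\{T=0\}$. The vector $G$ below plays the role of $\nabla\log T$.

\begin{Proposition}\label{prop_2s}
There is a measurable $\R^d$-valued function $G(t,u,T)$, with $\Y[T^m|G|^2]<\infty$, such that:
\begin{itemize}
\item[(i)] for $\Y$-a.e.\ $(t,u,T)$ with $T>0$, we have $w(t,u,\cdot)=\bar v^{G/T}$ as forms for $\nu_T$;
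\item[(ii)] $\Y[T^m\partial_i\varphi]=-m\,\Y[T^mG_i\,\varphi]$ for all smooth $\varphi(t,u)$ and all $i$.
\end{itemize}
\end{Proposition}
\begin{proof}
\emph{The limit is closed.} Let $b$ be a bond in a box $W$. Take $\Phi=\varphi(t,u)\phi(\eta,\alpha)$ with $\varphi,\phi$ bounded and continuous, and set
\[
\Psi(t,u,\eta)=\varphi(t,u)\,s_b^m\int K(\beta_b,d\alpha)\bigl[\phi(\eta^{b,\alpha},\beta_b)-\phi(\eta,\alpha)\bigr]\,.
\]
By (A4), $s_W^{-m}\Psi$ is bounded and continuous on $\{s_W>0\}$. By reversal invariance and since $\nabla_b\Pi_Wp=0$,
\[
\Av\int N\,\nabla_{x+b}p\ \Phi_x\,d\cc_{x+b}=S_W^N[s_W^{-m}\Psi]\,.
\]
After a shift of $x$, Lemma \ref{lem_comp}-(ii) shows that the left-hand side tends to $\Y[\nu_T^b[w_b\Phi]]$. The right-hand side tends to $P[F_W\Psi]=\Y[\nu_T^b[\Phi\,\nabla_bF_W]]$. Hence $w_b=\nabla_bF_W$ a.e.

\emph{The limit is solenoidal.} Take a smooth $\varphi(t,u)$ and a bounded continuous local $g$. The function $U=N^{-d-1}\sum_y\varphi(t,y/N)\tau_yg$ and its time derivative are $O(1/N)$. So $\int_0^{t_0}\mu_t[L_NU]\,dt\to0$. Moreover, uniformly,
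\[
N^{d+1}\nabla_{x+b_i}U=\varphi(t,x/N)\,\tau_x(\mathrm dg)_i+O(1/N)\,.
\]
By \eqref{parts} and Lemma \ref{lem_comp}-(ii) we get
\begin{equation}\label{sol}
\sum_iQ_i\bigl[\varphi\,w_i\,(\mathrm dg)_i\bigr]=0\,.
\end{equation}

To separate the values of $T$, take a smooth $\psi$ on $[0,\infty)$ vanishing outside $[0,T_0]$, and let $g_\ell=g\,\psi(T_{\Lambda_\ell})$. We claim that $(\mathrm dg_\ell)_i\to\psi(T)(\mathrm dg)_i$ in $L^2(Q_i)$. The terms $\nabla_{b_i}\tau_xg_\ell$ with $b_i\subset x+\Lambda_\ell$ give this limit by bounded convergence. There remain $O(\ell^{d-1})$ terms, for which $x+\Lambda_\ell$ contains exactly one endpoint of $b_i$. Their sum is at most $Cs_{b_i}/\ell$ in absolute value, which suffices on $\{T\le2T_0\}$. Furthermore, each of them is bounded and vanishes unless the energy in $(x+\Lambda_\ell)\setminus b_i$ is at most $\gamma T_0|\Lambda_\ell|$. This event is independent of the energies in $b_i$. For large $\ell$ its $\nu_T$-probability is at most $e^{-c\ell^d}$, uniformly in $T>2T_0$. Since $\Y[T^m]<\infty$, the claim follows.

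By \eqref{sol} for $g_\ell$, we get $\Y[\varphi\,\psi(T)\langle w,\mathrm dg\rangle_T]=0$. So $\langle w,\mathrm dg\rangle_T=0$ $\Y$-a.e. It is enough to use countably many $g$, chosen so that they approximate all the others boundedly and pointwise, with a fixed set of sites. Hence $w$ is solenoidal $\Y$-a.e.

\emph{Conclusion.} By Theorem \ref{teo2}, $w=\bar v^a$, and $a=a(t,u,T)$ is measurable by Lemma \ref{lem_B}. We put $G=Ta$, and $G=0$ if $T=0$. This gives (i), and $\Y[T^m|G|^2]<\infty$ by \eqref{kappa}. For (ii), we sum by parts and use $\Pi_{b_i}\chi_i=0$:
\begin{align*}
-c_m\Y[T^m\partial_i\varphi]&=\lim_N\Av N\varphi(t,x/N)\,\mu_t[\tau_x\chi_i]=\lim_NS^N_{b_i}[\varphi\,\chi_i\,s_{b_i}^{-m}]\\
&=P[\varphi\,\chi_iF_{b_i}]=\Y[\varphi\,\cB_i(w)]=m\,c_m\Y[\varphi\,T^mG_i]\,.\qedhere
\end{align*}
\end{proof}

\section{The local entropy inequality}\label{sec_flux}

We write $\Theta_x=\Theta(t,x/N)$ and $A(t,\theta)=\{x\in\T_N:\Theta_x>\theta\}$. This section is devoted to the following bound.

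\begin{Proposition}\label{prop_ent}
Let
\[
J_N:=N^{-d}\int_0^{t_0}dt\int_0^\infty d\theta\ \mu_t\bigl[L_N\log p_{A(t,\theta)}\bigr]\,.
\]
Then $\varlimsup_NJ_N\le\kappa\,\Y\bigl[T^m\bigl(G\cdot\nabla\Theta-\Theta|G|^2\bigr)\bigr]$.
\end{Proposition}

The bonds inside $A(t,\theta)$ will give the negative term, and the bonds crossing its boundary the other one. For the latter we need two lemmas on the function
\[
\xi_{A,b}:=\nabla_b\log p_A\,,
\]
which changes sign under the reversal. The first lemma bounds its positive part, with no information on $p$ beyond the mean energy.

\begin{Lemma}\label{lem_tail}
If $A$ contains exactly one endpoint of $b$, then
\[
\int(\xi_{A,b})_+^3\,p\,d\cc_b\le C\bigl(1+\mu_t[s_b]\bigr)\,.
\]
\end{Lemma}
\begin{proof}
By (A1) we may suppose that $b=(x,y)$ with $x\in A$. Let $f$ be the conditional density of $\eta_x$ given $\eta_{A\setminus\{x\}}$, with respect to $\lambda$. Then $\xi_{A,b}=\log f(\alpha s_b)-\log f(\eta_x)$. Set
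\[
Z_1=\log_+\frac1{f(\eta_x)(1+\eta_x)^{\gamma+1}}\,,\qquad Z_2=\log_+\bigl(f(\alpha s_b)(\alpha s_b)^\gamma\bigr)\,.
\]
We have
\[
(\xi_{A,b})_+\le Z_1+Z_2+(\gamma+1)\log(1+s_b)+\gamma\log(1/\alpha)+\gamma\log_+(1/s_b)\,.
\]
Since $f$ is the conditional density of $\eta_x$, $\mu_t[e^{Z_1}]\le1+\int(1+r)^{-\gamma-1}\lambda(dr)\le C$. Since $f$ has integral one, $\int_0^1e^{Z_2}d\alpha\le1+\Gamma(\gamma)$ for every $\eta$. By (A3) and H\"older's inequality, $Z_2$ and $\log(1/\alpha)$ have bounded third moments under $K(\beta_b,d\alpha)$. The integral is therefore at most
\[
C\mu_t\Bigl[s_b^m\bigl(1+Z_1^3+\log^3(1+s_b)+\log_+^3(1/s_b)\bigr)\Bigr]\le C\mu_t\bigl[1+s_b+Z_1^{3/(1-m)}\bigr]\,,
\]
where we used $0<m<1$.
\end{proof}

The second lemma is a microscopic form of the Clausius relation: when the energy $j_b$ leaves $A$, the function $\log p_A$ increases by $j_b/T$. Fix $i$ and $\ell$. For $b=(x,x+e_i)$ set
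\[
W_1=\{x-le_i:0\le l<\ell\}\,,\quad W_2=\{x+le_i:1\le l\le\ell\}\,,\quad W=W_1\cup W_2\,,
\]
and $\zeta_b:=j_b/T_W$. Also $\zeta_b$ changes sign under the reversal.

\begin{Lemma}\label{lem_clausius}
With the maximum taken over the sets $A$ such that $W_1\subset A\subset\T_N\setminus W_2$,
\[
\lim_{\ell\to\infty}\varlimsup_N\ \Av\max_A\int\bigl(1\wedge|\xi_{A,b}-\zeta_b|\bigr)\,p\,d\cc_b=0\,.
\]
The same holds with $W_1,W_2$ interchanged and $\zeta_b$ replaced by $-\zeta_b$.
\end{Lemma}
\begin{proof}
The two claims have the same proof, so we treat the first. Let $A=A(t,x)$ be a measurable choice of a maximizer and let $\tilde p=\Pi_Wp$. We consider the measures $\bbP=\Av p\,d\lambda$ and $\tilde\bbP=\Av\tilde p\,d\lambda$ on the variables $(t,x,\eta)$, and $\bbQ=\Av p\,d\cc_b$ on $(t,x,\eta,\alpha)$. Their masses are bounded. We have to show that $\xi_{A,b}-\zeta_b\to0$ in $\bbQ$-measure, as $N\to\infty$ and then $\ell\to\infty$.

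We use two facts. First, by \eqref{root} and \eqref{apriori}, the reversal changes $\bbQ$ by $O(1/N)$ in total variation. Second, for events $E$ not involving $\alpha$,
\begin{equation}\label{holder}
\bbQ(E)\le C\,\bbP(E)^{1-m}\,,\qquad\bbQ(E)\le C\,\tilde\bbP(E)^{1-m}+C_\ell/N\,.
\end{equation}
This follows from $\bbQ(E)\le C\,\bbP[s_b^m\1_E]$, from \eqref{TV} and from H\"older's inequality, because $\bbP[s_b]$ and $\tilde\bbP[s_b]=\bbP[s_W]/\ell$ are bounded.

By \eqref{TV}, $\bbP[\eta_x^m|1-\tilde p_A/p_A|]\le C_\ell/N$. Moreover $\varlimsup_N\bbQ(\eta_x\le\delta)\le Q_i(\eta_0\le\delta)$, which vanishes as $\delta\downarrow0$ by Lemma \ref{lem_loc}. By \eqref{holder} we deduce that $\log p_A-\log\tilde p_A\to0$ in $\bbQ$-measure as $N\to\infty$. By reversal the same holds at $\eta^{b,\alpha}$. So we may replace $\xi_{A,b}$ by $\tilde\xi:=\nabla_b\log\tilde p_A$. Again by reversal, it is enough to work on the event $\{\Delta>0\}$, where $\Delta:=-j_b$.

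Write $s_1,s_2$ for the energies in $W_1,W_2$, and let $r=\gamma\ell>1$. At fixed $\eta_{A\setminus W_1}$, the marginal $\tilde p_{A\cup W_2}$ is a function $\phi(s_1+s_2)$. Hence
\[
\tilde p_A=\frac1{\Gamma(r)}\int_{s_1}^\infty\phi(s)(s-s_1)^{r-1}ds\,.
\]
The jump replaces $s_1$ by $s_1+\Delta$. Treating $\Delta>0$ as a parameter, and writing $\tilde E$ for the expectation under $\tilde p\,d\lambda$, we obtain
\[
e^{\tilde\xi}=\tilde E\bigl[(1-\Delta/s_2)_+^{r-1}\,\big|\,\eta_A\bigr]\,,\qquad e^{\zeta_b}=e^{-2r\Delta/(s_1+s_2)}\,.
\]
Since $s_1$ is a function of $\eta_A$, it follows that $|e^{\tilde\xi}-e^{\zeta_b}|\le\tilde E[\omega_1|\eta_A]+\omega_2$, where
\[
\omega_1=\sup_{v\ge0}\Bigl|\Bigl(1-\frac{vs_1}{rs_2}\Bigr)_+^{r-1}-e^{-v}\Bigr|\,,\qquad\omega_2=\sup_{v\ge0}\bigl|e^{-v}-e^{-2vs_1/(s_1+s_2)}\bigr|\,.
\]
Both quantities are at most $1$, and they tend to zero when $r\to\infty$ and $s_1/s_2\to1$. Under $\tilde p\,d\lambda$, the ratio $s_1/s_2$ is distributed as the ratio of two independent Gamma variables of shape $r$. So the bound has $\tilde\bbP$-integral tending to zero as $\ell\to\infty$, uniformly in $N$. By \eqref{holder}, $e^{\tilde\xi}-e^{\zeta_b}\to0$ in $\bbQ$-measure on $\{\Delta>0\}$.

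Finally, $|\zeta_b|\le s_b/T_W$ and $\tilde E[s_b/T_W]=2\gamma$. By \eqref{holder}, $\varlimsup_N\bbQ(|\zeta_b|>R)\le CR^{m-1}$ for all $\ell$. We can therefore take logarithms.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_ent}]
Only the bonds meeting $A=A(t,\theta)$ contribute to $J_N$. We fix $i$ and consider the bonds $b=(x,x+e_i)$.

\emph{Bonds inside $A$.} By \eqref{parts} applied on $A$, $\mu_t[L_b\log p_A]\le-2\cD_b(p_A)\le0$. Let $\Phi(t,u,\eta,\alpha)$ be bounded and continuous, and depend on $\eta$ only through a box $V\supset b_i$. If $\theta<\min_{y\in x+V}\Theta_y$, then $A\supset x+V$. In that case \eqref{root} for $p_A$ gives
\[
2N^2\cD_b(p_A)\ge\int\Bigl(N\nabla_bp\ \Phi_x-\frac12\,p\,\Phi_x^2\Bigr)d\cc_b-N\|\Phi\|_\infty\cD_b(p)\,,
\]
where we used that $\cD_b(p_A)\le\cD_b(p)$ by convexity. We integrate over these $\theta$ and discard the others. The $\varlimsup$ of the contribution to $J_N$ is then at most $-Q_i[\Theta(w_i\Phi-\Phi^2/2)]$. We let $\Phi\to w_i$ in $L^2(Q_i)$ and sum over $i$. By \eqref{kappa} and Proposition \ref{prop_2s}, we get the upper bound
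\[
-\frac12\sum_iQ_i[\Theta w_i^2]=-\kappa\,\Y[\Theta\,T^m|G|^2]\,.
\]

\emph{Bonds with one endpoint in $A$.} This case occurs when $\theta$ lies in the interval $I_x$ between $\Theta_x$ and $\Theta_{x+e_i}$. We have $N|I_x|=|\partial_i\Theta(t,x/N)|+O(1/N)$. By \eqref{parts} the contribution to $J_N$ is
\begin{equation}\label{flux}
\Av\,N\int_{I_x}d\theta\ \Bigl(-\frac N2\int\nabla_bp\ \xi_{A,b}\,d\cc_b\Bigr)\,.
\end{equation}
Write $\xi=\xi_{A,b}$, and let $[\,\cdot\,]_R$ denote truncation at $\pm R$, with $R\ge1$. By reversal and since $-\nabla_bp\le2\sqrt p\,|\nabla_b\sqrt p|$,
\begin{align*}
-\frac N2\int\nabla_bp\,(\xi-[\xi]_R)\,d\cc_b&=-N\int\nabla_bp\,(\xi-R)_+\,d\cc_b\\
&\le2N\cD_b(p)^{1/2}\Bigl(R^{-1}\int\xi_+^3\,p\,d\cc_b\Bigr)^{1/2}.
\end{align*}
By Lemma \ref{lem_tail} and \eqref{apriori}, the quantity \eqref{flux} exceeds its version with $[\xi]_R$ by at most $CR^{-1/2}$.

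In the truncated version, the pairs $(t,x)$ with $|\partial_i\Theta|\le N^{-1/2}$ contribute $O(RN^{-1/2})$. For the other pairs, at fixed $\ell$ and for large $N$, $\Theta$ is strictly monotone along the segment $W$. If $\partial_i\Theta<0$, then $W_1\subset A\subset\T_N\setminus W_2$. If $\partial_i\Theta>0$, the same holds with $W_1,W_2$ interchanged. By \eqref{root}, \eqref{apriori}, the Schwarz inequality and Lemma \ref{lem_clausius}, we may replace $[\xi]_R$ by $[\zeta_b]_R$ in the first case and by $-[\zeta_b]_R$ in the second. The error vanishes as $N\to\infty$ and then $\ell\to\infty$.

Up to such errors we are left with $\frac12M_i^N\bigl[\partial_i\Theta\,[\zeta_{b_i}]_R\bigr]$. By Lemma \ref{lem_comp}-(ii) it converges to $\frac12Q_i\bigl[\partial_i\Theta\,w_i\,[\zeta_{b_i}]_R\bigr]$. As $\ell\to\infty$ we have $\zeta_{b_i}\to j_{b_i}/T$ a.e. Moreover $Q_i[(j_{b_i}/T)^2]\le C\,\Y[T^m]<\infty$. Letting $\ell\to\infty$ and then $R\to\infty$, we find that the $\varlimsup$ of \eqref{flux} is at most
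\[
\frac12Q_i\bigl[\partial_i\Theta\,w_i\,j_{b_i}/T\bigr]=\kappa\,\Y[T^mG_i\,\partial_i\Theta]\,,
\]
by \eqref{kappa} and Proposition \ref{prop_2s}. It remains to sum over $i$.
\end{proof}

\section{Proof of Theorem \ref{teo1}}\label{sec_proof}

Let $H_t(A)$ be the relative entropy of the marginals of $\mu_t$ and $\nu^N_{\Theta(t,\cdot)}$ on $A$:
\begin{equation}\label{HA}
H_t(A)=\int p_A\log p_A\,d\lambda+\sum_{x\in A}\Bigl(\frac{\mu_t[\eta_x]}{\Theta_x}+\gamma\log\Theta_x\Bigr)\,.
\end{equation}
It is nonnegative and increasing in $A$. It is superadditive on disjoint sets, since the reference measure is a product. We set
\[
\cH_N(t)=N^{-d}H_t(\T_N)\,,\qquad\cR_N(t)=N^{-d}\int_0^\infty H_t(A(t,\theta))\,d\theta\,.
\]
Then
\begin{equation}\label{equiv}
\Theta_-\cH_N\le\cR_N\le\Theta_+\cH_N\,.
\end{equation}
In this section $t_0$ varies in a fixed bounded interval, and the constants are uniform in $t_0$.

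\subsection{The derivative of $\cR_N$}
We have $A(t',\theta)\subset A(t,\theta-C|t-t'|)$. Hence replacing the sets $A(t,\theta)$ by $A(t',\theta)$ changes $\cR_N(t)$ by at most $C|t-t'|\cH_N(t)$. For fixed $A$, \eqref{regular} and \eqref{HA} give
\[
\frac d{dt}H_t(A)=\mu_t[L_N\log p_A]+\sum_{x\in A}\frac1{\Theta_x}\Bigl\{\frac d{dt}\mu_t[\eta_x]-\partial_t\Theta_x\Bigl(\frac{\mu_t[\eta_x]}{\Theta_x}-\gamma\Bigr)\Bigr\}\,.
\]
We now integrate in $\theta$. Since $\int_0^\infty\1(x\in A(t,\theta))\,d\theta=\Theta_x$, the factor $1/\Theta_x$ disappears. The terms $\frac d{dt}\mu_t[\eta_x]$ then add up to zero, by conservation of energy. We conclude that $\cR_N$ is Lipschitz and
\begin{equation}\label{main}
\cR_N(t_0)-\cR_N(0)\le C\int_0^{t_0}\cH_N\,dt+J_N+J_N'\,,
\end{equation}
where $J_N':=-\Av\partial_t\Theta_x\bigl(\mu_t[\eta_x]/\Theta_x-\gamma\bigr)$.

\subsection{The term $J_N'$}
Let $r=\gamma|\Lambda_\ell|$ and $Z_x=r^{-1}\sum_{y\in x+\Lambda_\ell}\eta_y/\Theta_y$. By \eqref{apriori},
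\[
J_N'=-\gamma\Av\partial_t\Theta_x\,\mu_t[Z_x-1]+O(\ell/N)\,.
\]
We use the elementary inequalities
\begin{equation}\label{elem}
0\le z-1-\frac{z^m-1}m\le I(z):=z-1-\log z\,,\qquad z>0\,.
\end{equation}
Under the local equilibrium, $rZ_x$ is a Gamma variable of shape $r$ and scale $1$. By Chernoff's bound, $rI(Z_x)$ exceeds $v$ with probability at most $2e^{-v}$. So $e^{rI(Z_x)/2}$ has mean at most $3$, and the entropy inequality gives
\[
\mu_t[I(Z_x)]\le\frac2r\bigl(H_t(x+\Lambda_\ell)+\log3\bigr)\,.
\]
The translates of $\Lambda_\ell$ can be split into $C\ell^d$ families of disjoint sets. By superadditivity,
\[
N^{-d}\sum_x\mu_t[I(Z_x)]\le C\cH_N(t)+C\ell^{-d}\,,
\]
with $C$ independent of $\ell$. By \eqref{elem}, at this cost we can replace $Z_x-1$ by $(Z_x^m-1)/m$.

Now $Z_x=(1+O(\ell/N))\,T_{x+\Lambda_\ell}/\Theta_x$. We let $N\to\infty$ along a subsequence as in Lemma \ref{lem_comp}, and then $\ell\to\infty$. Since $\int_\T\partial_t\Theta\,du=0$, we obtain
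\[
\varlimsup_N\Bigl(J_N'-C\int_0^{t_0}\cH_N\,dt\Bigr)\le-\frac\gamma m\,\Y\bigl[T^m\Theta^{-m}\partial_t\Theta\bigr]\,.
\]
By \eqref{heat}, $\gamma\Theta^{-m}\partial_t\Theta=\kappa\bigl(\sum_i\partial_i^2\Theta+m|\nabla\Theta|^2/\Theta\bigr)$. By Proposition \ref{prop_2s}-(ii) with $\varphi=\partial_i\Theta$, the right-hand side above equals
\begin{equation}\label{last}
\kappa\,\Y\bigl[T^m\bigl(G\cdot\nabla\Theta-|\nabla\Theta|^2/\Theta\bigr)\bigr]\,.
\end{equation}

\subsection{Conclusion}
The sum of \eqref{last} and the bound in Proposition \ref{prop_ent} is
\[
-\kappa\,\Y\bigl[\Theta\,T^m\,|G-\nabla\log\Theta|^2\bigr]\le0\,.
\]
Every subsequence contains one as in Lemma \ref{lem_comp}. Hence \eqref{main}, \eqref{equiv} and the hypothesis $\cH_N(0)\to0$ give, along the full sequence,
\[
\varlimsup_N\Bigl(\Theta_-\cH_N(t_0)-C\int_0^{t_0}\cH_N\,dt\Bigr)\le0\,.
\]
The functions $\cH_N$ are uniformly bounded by \eqref{apriori}. By Fatou's lemma, $\bar\cH:=\varlimsup_N\cH_N$ satisfies $\bar\cH(t_0)\le C\int_0^{t_0}\bar\cH\,dt$ for every $t_0$. Gronwall's lemma gives $\bar\cH\equiv0$. \qed

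\appendix

\section{Proof of Lemma \ref{lem_caputo}}\label{app}

We follow \cite{C}. The case $|W|=2$ is trivial. Let $|W|=3$ and $s_W=1$. Each $\Pi_{\{x,y\}}$ is then the conditional expectation given the third energy. The conditional expectation of a function of one energy, given another one, is the self-adjoint operator $R\phi(r)=\int\phi(\alpha(1-r))\,\pi(d\alpha)$. It preserves the degree of polynomials, so on centered functions its eigenvalues are $\varrho_l=(-1)^l\pi[\alpha^l]$, $l\ge1$.

On centered functions, the sum of the three projections has the same norm as the $3\times3$ block operator with the identity on the diagonal and $R$ elsewhere. This norm is
\[
\sup_l\max\{1+2\varrho_l,\,1-\varrho_l\}=1+2\varrho_2=2-\varrho\,,\qquad\varrho:=\frac\gamma{2\gamma+1}\,.
\]
Set $\cA_V=\sum_{\{x,y\}\subset V}(1-\Pi_{\{x,y\}})$. We have shown that $\cA_V^2\ge(1+\varrho)\cA_V$ when $|V|=3$.

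Now let $|W|=n\ge3$. Projections associated to disjoint pairs commute, so their product is nonnegative. Each pair lies in $n-2$ triples, and two distinct overlapping pairs lie in exactly one. Hence
\[
\cA_W^2\ge\sum_{V\subset W,\,|V|=3}\cA_V^2-(n-3)\cA_W\ge\bigl(1+\varrho(n-2)\bigr)\cA_W\ge\varrho\,n\,\cA_W\,.
\]
By Lemma \ref{lem_gap} the kernel of $\cA_W$ on the simplex consists of the constants, and the claim follows. \qed

\begin{thebibliography}{99}

\bibitem{A} G. Allaire, \emph{Homogenization and two-scale convergence}. SIAM J. Math. Anal. {\bf 23} (1992).

\bibitem{BGST} P. B\'alint, T. Gilbert, D. Sz\'asz, I.P. T\'oth, \emph{What mathematical billiards teach us about statistical physics?} Pure Appl. Funct. Anal. {\bf 6} (2021).

\bibitem{BS} K. Bannai, M. Sasada, \emph{Varadhan's decomposition of shift-invariant closed $L^2$-forms for large scale interacting systems on Euclidean lattices}. arXiv:2111.08934.

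\bibitem{BLR} F. Bonetto, J.L. Lebowitz, L. Rey-Bellet, \emph{Fourier's law: a challenge to theorists}. In: Mathematical Physics 2000, Imperial College Press (2000).

\bibitem{BFN} J. B\v rezina, E. Feireisl, A. Novotn\'y, \emph{Stability of strong solutions to the Navier--Stokes--Fourier system}. SIAM J. Math. Anal. {\bf 52} (2020).

\bibitem{C} P. Caputo, \emph{On the spectral gap of the Kac walk and other binary collision processes}. ALEA {\bf 4} (2008).

\bibitem{CPT} E.A. Carlen, G. Posta, I.P. T\'oth, \emph{Spectral gap for the stochastic exchange model}. Preprint (2025).

\bibitem{F1} A. Faggionato, \emph{Scaling limit of the directional conductivity of random resistor networks on simple point processes}. arXiv:2108.11258.

\bibitem{F2} A. Faggionato, \emph{Stochastic homogenization of random walks on point processes}. arXiv:2009.08258.

\bibitem{FN} E. Feireisl, A. Novotn\'y, \emph{Weak--strong uniqueness property for the full Navier--Stokes--Fourier system}. Arch. Ration. Mech. Anal. {\bf 204} (2012).

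\bibitem{FGHS} C. Franceschini, P. Gon\c calves, K. Hayashi, M. Sasada, \emph{Degree-preserving conservative processes and a unified approach for their hydrodynamics}. arXiv:2604.03548.

\bibitem{Fr} J. Fritz, \emph{On the diffusive nature of entropy flow in infinite systems: remarks to a paper by Guo--Papanicolau--Varadhan}. Comm. Math. Phys. {\bf 133} (1990).

\bibitem{FGW} T. Funaki, C. Gu, H. Wang, \emph{Quantitative homogenization and hydrodynamic limit of nongradient exclusion process}. Comm. Pure Appl. Math. {\bf 79} (2026).

\bibitem{FUY} T. Funaki, K. Uchiyama, H.-T. Yau, \emph{Hydrodynamic limit for lattice gas reversible under Bernoulli measures}. IMA Vol. Math. Appl. {\bf 77} (1996).

\bibitem{GG1} P. Gaspard, T. Gilbert, \emph{Heat conduction and Fourier's law by consecutive local mixing and thermalization}. Phys. Rev. Lett. {\bf 101} (2008).

\bibitem{GG2} P. Gaspard, T. Gilbert, \emph{On the derivation of Fourier's law in stochastic energy exchange systems}. J. Stat. Mech. (2008).

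\bibitem{GG3} P. Gaspard, T. Gilbert, \emph{Heat transport in stochastic energy exchange models of locally confined hard spheres}. J. Stat. Mech. (2009).

\bibitem{GG4} P. Gaspard, T. Gilbert, \emph{Dynamical contribution to the heat conductivity in stochastic energy exchanges of locally confined gases}. J. Stat. Mech. (2017).

\bibitem{GKS} A. Grigo, K. Khanin, D. Sz\'asz, \emph{Mixing rates of particle systems with energy exchange}. Nonlinearity {\bf 25} (2012).

\bibitem{H} F. Hern\'andez, \emph{Equilibrium fluctuations for a nongradient energy conserving stochastic model}. Markov Process. Related Fields (2014).

\bibitem{HS} R. Holley, D. Stroock, \emph{In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state}. Comm. Math. Phys. {\bf 55} (1977).

\bibitem{KL} C. Kipnis, C. Landim, \emph{Scaling limits of interacting particle systems}. Springer (1999).

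\bibitem{KMP} C. Kipnis, C. Marchioro, E. Presutti, \emph{Heat flow in an exactly solvable model}. J. Stat. Phys. {\bf 27} (1982).

\bibitem{LSU} O.A. Lady\v zenskaja, V.A. Solonnikov, N.N. Ural'ceva, \emph{Linear and quasi-linear equations of parabolic type}. Amer. Math. Soc. (1968).

\bibitem{LOS} C. Liverani, S. Olla, M. Sasada, \emph{Diffusive scaling in energy Ginzburg--Landau dynamics}. Preprint (2015).

\bibitem{Nu} G. Nguetseng, \emph{A general convergence result for a functional related to the theory of homogenization}. SIAM J. Math. Anal. {\bf 20} (1989).

\bibitem{OS} S. Olla, M. Sasada, \emph{Macroscopic energy diffusion for a chain of anharmonic oscillators}. Probab. Theory Related Fields {\bf 157} (2013).

\bibitem{Q} J. Quastel, \emph{Diffusion of color in the simple exclusion process}. Comm. Pure Appl. Math. {\bf 45} (1992).

\bibitem{S1} M. Sasada, \emph{Spectral gap for stochastic energy exchange model with nonuniformly positive rate function}. Ann. Probab. {\bf 43} (2015).

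\bibitem{S2} M. Sasada, \emph{Thermal conductivity for stochastic energy exchange models}. Preprint (2016).

\bibitem{V} S.R.S. Varadhan, \emph{Nonlinear diffusion limit for a system with nearest neighbor interactions II}. Pitman Res. Notes Math. Ser. {\bf 283} (1993).

\bibitem{Yau} H.-T. Yau, \emph{Relative entropy and hydrodynamics of Ginzburg--Landau models}. Lett. Math. Phys. {\bf 22} (1991).

\bibitem{ZP} V.V. Zhikov, A.L. Piatnitski, \emph{Homogenization of random singular structures and random measures}. Izv. Math. {\bf 70} (2006).

\end{thebibliography}

\end{document}
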